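\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[ruled,vlined]{algorithm2e}
\DontPrintSemicolon
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Call}{\textnormal{\textsc{Call}}}
\DeclareMathOperator{\rt}{rt}

\title{A Near-Optimal Competitive Algorithm\\for Online Exploration of Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To explore a directed graph online, an agent has to traverse all edges of an unknown strongly connected digraph, and it finds out where an edge leads only by taking it.
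The difficulty of this problem of Deng and Papadimitriou is governed by the deficiency $d$, the number of edges that must be added to make the graph Eulerian.
The best published bounds on the competitive ratio are $\Omega(d)$, from the 1990s, and $O(d^8)$, from 2005.
We give a deterministic algorithm with competitive ratio $O(d\log^{16}m)$ on graphs with $m$ edges. It needs to know neither $d$ nor $m$.
The linear lower bound is therefore tight up to a factor polylogarithmic in the size of the graph.
The analysis charges the agent's moves to edge lengths reduced by the distance to the vertex that is finished last.
The agent does not know these lengths, but it can force their explored total to grow steadily by dividing its time among at most $d+1$ trails.
\end{abstract}

\section{Introduction}\label{sec:intro}

An agent that explores a directed graph cannot simply undo a move.
In the model of Deng and Papadimitriou~\cite{DP99}, it starts at a vertex $s$ of an unknown strongly connected digraph with $m$ edges.
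It sees the outgoing edges of its current vertex, but not where they lead.
It has to traverse all edges and come back to $s$, and its number of moves is measured against $\OPT$, the length of a shortest closed walk through all edges.

This is one of the two classical forms of online graph exploration.
In the other, due to Kalyanasundaram and Pruhs~\cite{KP94}, the agent visits the vertices of a weighted undirected graph.
For that form, Klimm~\cite{Kli26} and Balig\'acs~\cite{Bal26} recently obtained the first sublogarithmic competitive ratios, and Balig\'acs, Coester, and Zbysi\'nski~\cite{BCZ26} then obtained a constant one.
In the directed form, a polynomial gap has remained.

In an Eulerian graph, an agent that keeps taking new edges can get stuck only where it began, and two traversals per edge suffice.
The \emph{deficiency} $d$ is the least number of edges whose addition makes the graph Eulerian.
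If $d>0$, the agent may get stuck far from all remaining work and has to decide where to continue.
Deng and Papadimitriou~\cite{DP99} showed that $d^{O(d)}m$ moves suffice. They also reported a construction of Koutsoupias that forces $\Omega(d^2m)$ moves, and hence a competitive ratio of $\Omega(d)$.
Albers and Henzinger~\cite{AH00} lowered the upper bound to $d^{O(\log d)}m$, and Fleischer and Trippen~\cite{FT05} gave the first polynomial competitive ratio, $O(d^8)$.
The recent account in~\cite{Bal26} still lists $\Omega(d)$ and $O(d^8)$ as the best known bounds.

\subsection{Results and techniques}\label{sec:results}

We show that the lower bound is tight up to polylogarithmic factors.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, without knowing $d$ or $m$, explores every strongly connected digraph with $m$ edges and deficiency $d\ge1$ using $O(d\log^{16}m)\cdot\OPT$ moves.
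\end{theorem}

\begin{table}[tb]
\caption{Deterministic competitive ratios for digraphs with $m$ edges and deficiency $d$.}\label{tab:ratios}
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Lower bound & $\Omega(d)$ & Koutsoupias, see~\cite{DP99}\\
\midrule
Upper bounds & $d^{O(d)}$ & Deng and Papadimitriou~\cite{DP99}\\
 & $d^{O(\log d)}$ & Albers and Henzinger~\cite{AH00}\\
 & $O(d^8)$ & Fleischer and Trippen~\cite{FT05}\\
 & $O(d\log^{16}m)$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{table}

Table~\ref{tab:ratios} compares this with the earlier bounds.
The lower bound already holds on graphs with $O(d^2)$ edges (Appendix~\ref{app:tight}).
For every bound on the number of edges between that size and $2^{d^{o(1)}}$, the optimal competitive ratio is thus $d^{1+o(1)}$.
We do not obtain a near-linear bound in terms of $d$ alone, and we have not tried to minimize the exponent $16$.

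Since $\Omega(d^2m)$ moves are sometimes necessary, comparing the agent with $m$ cannot give a ratio below order $d^2$.
The analysis must recognize when $\OPT$ is large.
Let $x$ be the last vertex whose outgoing edges become explored, and reduce the edge lengths by the distances to $x$.
The reduced lengths are nonnegative, sum to at most $\OPT$, and vanish on a shortest-path tree towards $x$.
Consider the graph formed by the explored tree edges and the recently explored edges.
Each of its sink components contains a vertex with an unexplored edge, and it has small diameter as long as the recent edges have small reduced length.
Suppose the agent spends a round working in every small neighbourhood that could be such a component.
Then either some component gains reduced length, or every component becomes linked to another one.
In the second case their number halves, as in Bor\r{u}vka's algorithm, so this case is rare.

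The explored edges are kept in at most $d+1$ trails, and the candidate neighbourhoods lie at a few marked points of each trail.
Serving all of them costs a factor of about $d$ more than serving the right one.
Two devices prevent a second factor of $d$.
First, an agent that gets stuck does not walk back. It resumes whichever task was interrupted at the place where it is stuck.
Second, work on a trail proceeds from its end by repeated halving, which limits how often the agent is thrown out of the neighbourhood it is serving.

We apply this scheme recursively at geometrically decreasing scales.
A constant-factor loss per scale would be too much, so the neighbourhoods of a round must be almost disjoint, although distances shrink while the round is in progress.
We achieve this with a low-diameter partition and a potential that measures the growth of balls.

\subsection{Related work}\label{sec:related}

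Organizing the explored edges into walks that end where the agent gets stuck goes back to~\cite{DP99} and is the basis of the chains and tokens of~\cite{AH00}.
Albers and Henzinger also prove superpolynomial lower bounds for their own algorithm and several other natural ones.
Kwek~\cite{Kwe97} explores with $\min\{mn,dn^2+m\}$ moves on $n$ vertices, which is efficient on dense graphs.
If the agent only has to visit all vertices of a digraph, the optimal ratio is linear in $n$~\cite{FW16}.

Hierarchies of clusters were used for undirected exploration by Megow, Mehlhorn, and Schweitzer~\cite{MMS12}.
As in~\cite{Kli26,Bal26}, the ratio between our consecutive scales grows with the size of the graph.
Our interleaving of tasks treats the starts of the trails as robots that an adversary activates one at a time, as in asynchronous collective tree exploration~\cite{Cos24}.
The rule that assigns them to tasks, with its harmonic bound, is that of the urn game of Cosson, Massouli\'e, and Viennot~\cite{CMV23}.
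The partition uses the exponential shifts of Miller, Peng, and Xu~\cite{MPX13}, analysed as in~\cite{MPVX15}.
Reduced lengths are the usual dual certificate for the directed postman problem~\cite{EJ73}.

\section{Model and preliminaries}\label{sec:model}

An instance consists of a strongly connected directed multigraph $G=(V,E)$ with $m=|E|$ and a start vertex $s$.
The agent recognizes vertices and can tell the outgoing edges of a vertex apart. It does not see incoming edges.
Each move costs $1$, and computation is free.
The \emph{surplus} of a vertex is its in-degree minus its out-degree if this is positive, and $0$ otherwise.
The deficiency $d\ge1$ is the sum of all surpluses.
Adding $d$ suitable simple paths makes $G$ Eulerian, so $m\le\OPT\le(d+1)m$.
Logarithms are to base $2$.

\begin{lemma}\label{lem:dual}
Fix $x\in V$, let $\pi(v)$ be the distance from $v$ to $x$ in $G$, and put $c(e)=1+\pi(v)-\pi(u)$ for $e=(u,v)$.
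Then $c\ge0$, and every vertex other than $x$ has an outgoing edge with $c(e)=0$.
The $c$-length of a closed walk equals its number of edges, and $\sum_{e\in E}c(e)\le\OPT$.
\end{lemma}
\begin{proof}
We have $\pi(u)\le1+\pi(v)$, with equality on the first edge of a shortest path to $x$.
The $\pi$-terms cancel along a closed walk. An optimal walk is closed and contains every edge.
\end{proof}

Until Section~\ref{sec:return}, the agent may request a \emph{return path}, that is, a simple path in $G$ from its current vertex to $s$.

\paragraph{Probes and trails.}
An edge is \emph{explored} once it has been traversed in a probe, and a vertex is \emph{finished} if all its outgoing edges are explored.
A \emph{probe} starts at an unfinished vertex $v$ and takes unexplored edges until it gets stuck at a finished vertex $u$.
It is \emph{closed} if $u=v$ and \emph{open} otherwise.

The algorithm maintains a collection of walks called \emph{trails}.
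An open probe is put in front of a trail that starts at $u$, if there is one. Otherwise it forms a new trail.
The first probe, made from $s$, forms a trail even if it is closed.
If $u$ had not been visited before the probe, the agent requests a return path and follows it up to the first vertex that had been.
These edges are appended to the probe as \emph{duplicates}. They do not become explored.
The \emph{map} $K$ consists of the explored edges and the duplicates.

Every edge $e$ of a trail carries an \emph{excursion}, a closed walk at the tail of $e$ that is initially empty.
A vertex \emph{lies on} $e$ if it is the tail of $e$ or belongs to its excursion, and $e$ is \emph{clear} if all vertices lying on it are finished.
To \emph{clear} $e$, the agent walks along the excursion and probes from each vertex until that vertex is finished.
A closed probe is inserted into the excursion at the current point.
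All probes except the first are made in this way. In particular, a clear edge stays clear.

\begin{lemma}\label{lem:trails}
After every probe, the following statements hold.
\begin{enumerate}
\item[(a)] The probe, with its duplicates, ends at a previously visited vertex. The map is strongly connected, each of its vertices lies on a trail edge, and no edge has two duplicates.
\item[(b)] If $j\ge1$ trails were formed by open probes that got stuck at $u$, then the number of explored edges entering $u$ exceeds the out-degree of $u$ by at least $j$. Hence there are at most $d+1$ trails.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows by induction from the construction. Note that an edge is duplicated only in the probe during which its tail is first visited.
For (b), ignore the duplicates. The explored edges are then partitioned into trails and closed walks.
When an open probe forms a new trail at $u$, all edges leaving $u$ are explored and no trail starts at $u$.
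The number of explored edges entering $u$ thus exceeds its out-degree by the number of trails ending at $u$.
\end{proof}

The \emph{round-trip distance} $\rt(u,v)$ is the distance from $u$ to $v$ in $K$ plus the distance from $v$ to $u$.
It is a metric, and it never increases.
We partition it with the next lemma, which is proved in Appendix~\ref{app:partition}.

\begin{lemma}\label{lem:partition}
Let $L\ge1$ be an integer and $t>0$. Let $D$ be a pseudometric, possibly with infinite values, on at most $2^L$ points with positive weights $\omega$.
There is a partition into sets of diameter at most $64tL(L+2)$ such that the number $\nu(a)$ of sets within distance $2t$ of a point $a$ satisfies
\[
\nu(a)\le L+1\quad\text{for all }a,\qquad \sum_a\omega(a)\nu(a)\le\Bigl(1+\frac1L\Bigr)\sum_a\omega(a).
\]
\end{lemma}

\section{The algorithm}\label{sec:algorithm}

Let $M\ge2$ be the smallest power of two that is at least the number of edges of $K$. Put
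\[
L=2\log M+2,\quad B=L^4,\quad R=B+(L+1)(3L+1),\quad t=8L+8,\quad \rho_\ell=2B^{\ell+1},
\]
and let $h\ge0$ be minimal with $B^{h+1}\ge M$.
Then $B^h\le M$ and $h+2\le L$, and all round-trip distances are at most $\rho_h$.

After the first probe, the \emph{main loop} makes calls at level $h$ (Algorithm~\ref{alg:call}) as long as $K$ has an unfinished vertex.
When it ends, all of $G$ is explored by strong connectivity.
For a call $I$, let $N_I$ be the set of edges added to $K$ since $I$ started.
A call $I$ at level $\ell$ is \emph{stopped} as soon as $|N_I|\ge B^\ell$ after a probe. Its running descendants are then \emph{interrupted}.
If a probe changes $M$, all calls are interrupted, and the main loop goes on with the same trails and the new parameters.

\begin{algorithm}[tb]
\small
\caption{$\Call(\ell,J)$}\label{alg:call}
\KwIn{Level $\ell$ and scope $J$, a growing set of blocks of the parent.}
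perform a pass on the blocks in $J$\;
\If{$\ell\ge1$}{
  \For{$R$ rounds}{
    partition the active blocks into cores by Lemma~\ref{lem:partition}\;
    \lForEach{core}{$\Call(\ell-1,\text{blocks admitted by this core})$}
  }
}
\end{algorithm}

In the rest of this section, $I$ is a call at level $\ell$ with parent $P$.

\paragraph{Blocks and scopes.}
A call cuts the trails into subwalks, its \emph{blocks}, which it hands to its children.
The main loop counts as a parent at level $h+1$. Its blocks are the whole trails, regarded as front blocks.
The call $I$ has two kinds of blocks.
\begin{itemize}
\item For each trail, the \emph{front block} of $I$ consists of the edges added to that trail since $I$ started. It may be empty. Its \emph{origin} is the front block of $P$ on the same trail.
\item For each block $\beta$ of $P$, take the edges that $\beta$ had when $I$ started, and delete the longest suffix that is clear at the end of the pass of $I$. What remains, if anything, is a \emph{rear block} of $I$ with origin $\beta$.
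\end{itemize}
The \emph{anchor} of a block is its last vertex. For an empty front block, it is the first vertex of the trail. Anchors never change.
A call has at most $h+2$ blocks per trail, and so at most $M(h+2)\le2^L$ blocks.

The call $I$ works on a growing set $J_I$ of blocks of $P$, its \emph{scope}.
The scope of a call at level $h$ contains all trails.
After the pass, a block of $I$ becomes \emph{active} once its origin is in $J_I$ and the anchors of the two blocks have round-trip distance at most $\rho_\ell$.
The front blocks of $I$ have weight $\omega=\ell$, and its rear blocks have weight $\omega=1$.
A front block of $P$ is the origin of at most one block of each kind, and a rear block of $P$ is the origin of at most one rear block.
Hence the active blocks have total weight at most $\omega(J_I)$, and there are at most $2|J_I|$ of them.

\paragraph{Rounds.}
For two active blocks $a,b$ of $I$, let $D(a,b)$ be the round-trip distance of their anchors divided by $\rho_{\ell-1}$.
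A block that is not yet active, or does not yet exist, is at distance $\infty$ from all others.
Define
\[
\varphi(a)=\sum_{i=1}^{t}\log\bigl|\{b:D(a,b)\le i\}\bigr|.
\]
This number lies in $[0,tL]$ and never decreases.
A block is \emph{calm} as long as its $\varphi$-value has grown by less than $t/2$ in the current round.
Thus each block stays calm throughout all but at most $2L$ rounds of $I$.

A round begins by partitioning the active blocks into \emph{cores} as in Lemma~\ref{lem:partition}.
It then makes one call at level $\ell-1$ for each core.
While this call runs, every calm block $a$ of the core \emph{admits} all blocks $b$ with $D(a,b)\le1$ to the scope of the call. Admitted blocks stay in the scope.
After each probe, active blocks and scopes are updated from the top level downwards.

\paragraph{Imports.}
Suppose that $I$ or a descendant makes an open probe while clearing an edge $e$.
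The probe is an \emph{import into $I$} if it is the first probe added to its trail since $I$ started and, after the update, the front block of $P$ on that trail is not in $J_I$.
The edge $e$ belongs to a block $\beta\in J_I$.
The import \emph{bars} $e$ and all edges that precede it in $\beta$, including those put in front of $\beta$ later.
This bar is \emph{lifted} when that front block enters $J_I$, and it expires when $I$ ends.

\paragraph{The pass.}
When $I$ starts, each block in $J_I$ gets a \emph{piece}.
This is its longest suffix that has at most $\rho_\ell$ edges, excursions included, and whose first vertex can be reached from the anchor by at most $\rho_\ell$ moves in $K$.
An edge of the piece is \emph{pending} if it is not clear and has not been barred at any moment of this pass.

Each piece has a \emph{task}, which is \emph{running} as long as the piece has a pending edge.
A task proceeds in \emph{steps}.
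If $n$ edges are pending when a step begins, the task clears the last $\lceil n/2\rceil$ of them in the order of the trail.
The step ends early if the task makes an import into any call.
In each step, the \emph{walk} of the task leads from the anchor by a shortest path to the first vertex of the piece, along the piece and the excursions being cleared, and by a shortest path back to the anchor.
The probes themselves are not part of this walk.

The agent executes one task at a time.
An open probe suspends the task, and the trail that receives the probe becomes \emph{parked} at the point of the task's walk where the probe started.
Suppose that, until then, this trail was parked on the walk of a task that is still running.
Then the agent now stands at that earlier parking point. It follows the walk of that task to its current end and resumes the task.
After any other open probe, the agent \emph{switches}. It also switches at the start of the pass and when its task ends without an open probe.
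To switch, it chooses a running task that has received the fewest switches, takes a shortest path in $K$ to the current end of its walk, and resumes it.
The pass ends when no task is running.

\section{Analysis of the algorithm}\label{sec:analysis}

We first bound the cost of a call, and then show that every call at level $h$ that is not interrupted is paid for by $\OPT$.
All statements about moments in time refer to moments between probes.

\subsection{Accounting of costs}

The bounds in this subsection also hold for calls that are stopped, interrupted, or still in progress. Here $J_I$ denotes the latest scope of $I$.

\begin{lemma}\label{lem:imports}
There are $O(L^2|J_I|)$ imports into $I$.
\end{lemma}
\begin{proof}
In this proof, bars are those caused by imports into $I$.
Each trail is imported at most once, and a lift requires its front block to enter $J_I$. So there are at most $|J_I|$ lifts.
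For each $\beta\in J_I$, divide time into intervals at the lifts of bars on $\beta$.
This gives at most $2|J_I|$ intervals. It suffices to show that $O(L^2)$ imports are made from edges of $\beta$ in one of its intervals.

After the first of these imports, the unbarred edges of $\beta$ form a suffix that can only shrink.
For each call running at that moment, mark the point that was the front of the trail when the call started.
The marks cut the suffix into at most $L$ \emph{parts}. Calls that start later do not cut the suffix.
Let the \emph{size} of a part be its number of edges that are neither clear nor barred.
From now on, the block of a task contains either all or none of these edges of a part.

At most $L$ steps that work on the suffix are already in progress, and each makes at most one import.
Consider a later step that begins with $n$ pending edges and ends with an import into $I$ from an edge $e$ of $\beta$.
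At its beginning, the parts in its block have total size at least $n$.
At its end, only edges after $e$ count, and at most $\lceil n/2\rceil-1<n/2$ of these are not clear.
So the size of some part falls by more than half during this step.
Steps that work on the same part do not overlap in time, sizes never grow, and they are below $2^L$.
Hence there are at most $L^2$ such steps.
\end{proof}

\begin{lemma}\label{lem:overlap}
The scopes of all children of $I$ have total weight at most $(1+O(1/L))B\,\omega(J_I)$.
\end{lemma}
\begin{proof}
Fix a round, and let $D_0$ and $\varphi_0$ denote the values at its start.
Suppose that $D_0(a,b)>2t$ and that $D(a,b)\le2$ at some moment of the round.
For $i\le t-2$, the $D$-ball of radius $i+2$ around $a$ contains the two disjoint $D_0$-balls of radius $i$ around $a$ and $b$.
Since $\log(p+q)\ge1+\frac12(\log p+\log q)$, summing over $i$ gives
\[
\varphi(a)\ge\frac{\varphi_0(a)+\varphi_0(b)}2+t-2-2L=\frac{\varphi_0(a)+\varphi_0(b)}2+\frac{3t}4 .
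\]
The same bound holds for $\varphi(b)$. Consequently,
\begin{equation}\label{eq:calm}
\text{if $a$ is calm, then $\varphi_0(a)>\varphi_0(b)+t/2$ and $b$ is not calm.}
\end{equation}

Now fix a block $b$. For each child of this round whose scope contains $b$, take a block that admitted $b$.
Call these blocks $a_1,a_2,\ldots$ in chronological order. They lie in distinct cores. Put $a_0=b$.
When $a_j$ admits $b$, it is calm and $D(a_j,a_i)\le2$ for all $i<j$.
Let $a_0$ be the first \emph{leader}, and let $a_j$ be the next leader whenever its $D_0$-distance from the latest leader exceeds $2t$.
By~\eqref{eq:calm}, $\varphi_0$ grows by more than $t/2$ from one leader to the next, so there are at most $2L+1$ leaders.
At most $L+1$ cores are within $D_0$-distance $2t$ of a leader. Thus $b$ is in at most $(2L+1)(L+1)$ scopes of this round.
If $b$ stays calm, then by~\eqref{eq:calm} it is the only leader, and it is in at most $\nu(b)$ scopes. Here $\nu(b)=0$ if $b$ was not active when the round began.

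Each block stays calm in all but $2L$ rounds, and the active blocks weigh at most $\omega(J_I)$.
By Lemma~\ref{lem:partition}, the total weight of the scopes is at most
\[
\bigl(R(1+1/L)+2L(2L+1)(L+1)\bigr)\,\omega(J_I)=\bigl(L^4+O(L^3)\bigr)\,\omega(J_I).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:cost}
If there are at most $k$ trails, then a call at level $h$ and its descendants make $O(kL^{15}B^h)$ moves outside probes.
\end{lemma}
\begin{proof}
We charge $O(L^{13}B^\ell|J_I|)$ moves to each call $I$ at level $\ell$.

\emph{Number of switches.}
The movement along the walks of the tasks consists of stretches that end with an open probe or with the end of a task.
A stretch begins either with a switch or at the parking point where an earlier stretch ended.
The stretches therefore link up into \emph{chains}, one per switch, and each chain moves forward along the walk of a single task.
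At the moment of a switch, the chains of the running tasks end at distinct parked trails.
Every trail that receives a probe in the pass is imported into $I$ or has its front block in $J_I$.
By Lemma~\ref{lem:imports}, the number $q$ of these trails is $O(L^2|J_I|)$.
If $i$ tasks are running, the chosen one has thus received at most $q/i$ switches before.
So the $i$th last task to end receives at most $q/i+1$ switches, and the pass has $O(qL+|J_I|)=O(L^3|J_I|)$ switches.

\emph{Chains.}
Every step at least halves the number of pending edges, so a task has at most $L$ steps.
While $I$ runs, the excursions of a piece grow by fewer than $B^\ell$ edges.
Hence the walk of a task, and each chain, has length $O(L\rho_\ell)$.

\emph{Regions.}
Let the \emph{region} of $I$ consist of the vertices within round-trip distance $3\rho_\ell$ of the anchor of a block in $J_I$.
It contains the pieces of $I$ with their excursions, and so every vertex at which a task of $I$ is suspended, resumed, or ended.
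It also contains the regions of the children, since their scopes consist of active blocks and $\rho_\ell+3\rho_{\ell-1}\le3\rho_\ell$.
Cores have diameter $O(L^3)$, so the region has round-trip diameter at most some $\Delta_\ell=O(L^3\rho_\ell)$. This also holds for $\ell=h$.

Suppose that an open probe made during $I$ is not an import into $I$.
Either it ends where an earlier probe made during $I$ started, or it ends on a front block in $J_I$.
In the second case its end is at most $\rho_\ell$ edges before the anchor, because the parent of $I$ had not been stopped or is the main loop.
In both cases there is a path of length $O(\Delta_\ell)$ from the end of the probe to its start.

\emph{Length of switches.}
The first switch within a call at level $h$ has length at most $\rho_h$.
Any other switch starts where the previous task ended or at the end of an open probe of that task.
In the latter case we route it through the start of the probe.
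If the probe is not an import into the call that made it, this return has length $O(\Delta_\ell)$, where $\ell$ is the level of that call.
It happens at most once per switch of that pass and once at its end.
Otherwise, consider the lowest call into which the probe is not an import. It exists because there are no imports at level $h$.
We charge the return to the import into its child. Thus an import into a call at level $\ell$ pays $O(\Delta_{\ell+1})=O(BL^3\rho_\ell)$.

The rest of the switch leads from the previous task to the next one.
It has length at most $\Delta_\ell$, where $\ell$ is the level of the lowest call $I$ during which both tasks are executed.
It is either a switch of the pass of $I$ or the first switch within one of the at most $2R|J_I|$ children of $I$.

\emph{Total.}
The charge to $I$ is $O\bigl((L^3+L^2B+R)L^3\rho_\ell|J_I|\bigr)=O(L^{13}B^\ell|J_I|)$.
Since $|J_I|\le\omega(J_I)$, it remains to sum the weights of the scopes.
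The scope at level $h$ has weight at most $kL$.
By Lemma~\ref{lem:overlap} and $h\le L$, the scopes at level $\ell$ have total weight at most $(1+O(1/L))^{h}B^{h-\ell}kL=O(kLB^{h-\ell})$.
Each of the at most $L$ levels thus contributes $O(kL^{14}B^h)$.
\end{proof}

\subsection{Progress of a call}

Fix a vertex $x$ and the function $c$ of Lemma~\ref{lem:dual}, and put $\mu(e)=1+c(e)$ for edges and their duplicates.
For each $v\ne x$, choose an outgoing edge with $c(e)=0$.
Let $T$ be the set of chosen edges that are explored at the current moment.
We consider only calls throughout which $x$ is unfinished. Since $\pi$ decreases along the chosen edges,
\begin{equation}\label{eq:tree}
\text{following $T$ from any vertex of $K$ leads to an unfinished vertex.}
\end{equation}
For an edge set $F$ and a vertex set $Z$, let $F[Z]$ be the set of edges of $F$ with tail in $Z$.
The next definition describes a part of the map that a call is bound to work on and cannot finish.

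\begin{definition}\label{def:witness}
Let $I$ be a call at level $\ell$ with parent $P$.
A \emph{witness} for $I$ is a pair $(F,Z)$ of a growing set of edges of $K$ and a growing nonempty set of vertices of $K$.
With $S$ denoting $Z$ at the start of $I$, it must satisfy the following at all moments of $I$.
\begin{enumerate}
\item[(W1)] $F$ contains the edges of all blocks of $P$ and their excursions. It grows exactly by $N_I$.
\item[(W2)] No edge of $F\cup T$ leaves $Z$, and every vertex of $Z$ reaches $S$ in $F\cup T$.
\item[(W3)] Every unfinished vertex of $Z$ lies on an edge of a block of $P$.
\item[(W4)] $|F[Z]|\le\rho_\ell$, and $\rt(u,v)\le\rho_\ell$ for all $u,v\in Z$.
\item[(W5)] Every block of $P$ with anchor in $Z$ is in $J_I$. No edge with tail in $Z$ is barred by an import into a proper ancestor of $I$.
\end{enumerate}
The \emph{gain} of the witness is the set of edges that are in $F[Z]$ at the end of $I$ but not at its start.
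\end{definition}

\begin{lemma}\label{lem:progress}
Let $I$ be a call at level $\ell$ that is not interrupted and has a witness with gain $\Gamma$. Then $|N_I|+\mu(\Gamma)\ge B^\ell$ at the end of $I$.
\end{lemma}
\begin{proof}
We use induction on $\ell$. Suppose that the inequality fails. Then $I$ is not stopped, so it completes its pass and its rounds, and none of its children is interrupted.
Let $F_0$ be the set $F[S]$ at the start of $I$, and let $F'=F\setminus F_0$.
The set $F'[Z]$ only grows and finally equals $\Gamma$, so
\begin{equation}\label{eq:small}
\mu(F'[Z])<B^\ell\quad\text{at all moments of $I$.}
\end{equation}

\emph{No edge with tail in $Z$ is barred.}
By (W5), only imports into $I$ matter.
Suppose that such an edge is barred by an import made while clearing $e$.
Follow its block to $e$, the excursion of $e$ to the start of the import, and the front block of $P$ on the imported trail to its anchor.
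By (W1) and (W2), this walk stays in $Z$.
So the front block is in $J_I$ by (W5), and the bar is not in force.

\emph{The pass clears every edge of a block of $P$ that has its tail in $S$.}
By (W1) and (W2), these edges form a suffix of the block, and at the start of $I$ this suffix and its excursions belong to $F[S]$.
If the suffix is nonempty, the anchor is in $S$.
By (W5) and (W4), the block is then in $J_I$ and the suffix is contained in its piece.
Its edges are never barred, so they are clear when the pass ends.

By~\eqref{eq:tree} and (W3), at the start of $I$ some unfinished vertex of $S$ lies on an edge of a block of $P$.
The tail of this edge is in $S$, because the excursion is a closed walk in $F$.
So the pass makes a probe and $|N_I|\ge1$.
This settles the case $\ell=0$. From now on, let $\ell\ge1$ and consider only moments after the pass.

\emph{The blocks of $I$.} We claim the following.
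\begin{enumerate}
\item[(a)] $F'$ contains the edges of all blocks of $I$ and their excursions.
\item[(b)] Every unfinished vertex of $Z$ lies on an edge of a block of $I$.
\item[(c)] Every block of $I$ with anchor in $Z$ is active.
\end{enumerate}
Front blocks and their excursions consist of edges of $N_I$.
If a rear block or one of its excursions contained an edge of $F_0$, then the last edge of the block would have its tail in $S$.
The pass would have cleared it, contrary to the definition of a rear block. This proves (a).
Claim (b) follows from (W3), since only clear edges are deleted in forming the blocks of $I$.
For (c), follow the origin of the block from the given anchor to the anchor of the origin. This walk stays in $Z$, so (W4) and (W5) apply.

\emph{Sinks.}
A \emph{sink} is a strong component of the graph $F'\cup T$ on $Z$ that no edge of this graph leaves.
By~\eqref{eq:tree}, every sink contains an unfinished vertex. By (b) and (a), it contains the anchor of a block of $I$.
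Hence there are between $1$ and $2^L$ sinks.
For two vertices $u,v$ of a sink, take simple paths from $u$ to $v$ and back within the sink.
Together they use no edge more than twice, and $c$ vanishes on $T$. Lemma~\ref{lem:dual} and~\eqref{eq:small} give
\begin{equation}\label{eq:diam}
\rt(u,v)\le2\mu(F'[Z])<2B^\ell=\rho_{\ell-1}.
\end{equation}

Every vertex of $Z$ reaches $S$ in $F'\cup T$, since the path in (W2) uses no edge of $F_0$ before its first vertex in $S$.
So for moments $\tau\le\tau'$, every vertex that is in $Z$ at $\tau'$ reaches, at $\tau'$, a sink of moment $\tau$.
In particular, every sink of $\tau'$ contains a sink of $\tau$.
Say that a sink $Y$ of moment $\tau$ \emph{survives} until $\tau'$ if it is contained in a sink of $\tau'$ that contains no other sink of $\tau$.
In this case the strong component containing $Y$ is a sink at all moments in between.
Indeed, every vertex reachable from $Y$ reaches a sink of $\tau$, and this sink can only be $Y$.

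\emph{Good rounds.}
Divide the rounds greedily into \emph{phases}.
A phase consists of as many consecutive rounds as some sink from its start survives, possibly none, followed by one further round if there is one.
After this further round, every sink contains at least two sinks from the start of the phase.
So there are at most $L+1$ phases.

For phase $i$, fix a sink that survives longest and a block $a_i$ with anchor in it.
Let $Y_i$ be the growing sink that contains it during the rounds it survives, and let $Y_i^*$ be the final value of $Y_i$.
The set $Y_i^*$ stays strongly connected, so every later sink either contains it or is disjoint from it.
A round of phase $i$ is \emph{good} if the fixed sink survives it, $a_i$ stays calm in it, and no $Y_j^*$ with $j<i$ becomes part of $Y_i$ during it.
A phase has at most $1+2L+L$ other rounds.
By the choice of $R$, at least $B$ rounds are good.

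Consider a good round of phase $i$. By (c), $a_i$ belongs to a core. Let $I'$ be the call for this core.
Then $(F',Y_i)$ is a witness for $I'$.
Properties (W1) and (W3) are (a) and (b), and (W2) holds because $Y_i$ is a sink.
Property (W4) follows from~\eqref{eq:small} and~\eqref{eq:diam}.
For (W5), a block with anchor in $Y_i$ is active by (c) and within distance $1$ of the calm block $a_i$ by~\eqref{eq:diam}, so it is admitted. Bars were excluded above.
By induction, the gain $\Gamma'$ of this witness satisfies $|N_{I'}|+\mu(\Gamma')\ge B^{\ell-1}$.

The sets $N_{I'}$ of the good rounds are disjoint subsets of $N_I$, and the gains $\Gamma'$ are subsets of $\Gamma$.
The gains within phase $i$ are disjoint because $F'[Y_i]$ only grows.
An edge gained in a phase $j<i$ is already in $F'$ and has its tail in $Y_j^*$.
It can enter $F'[Y_i]$ only when $Y_j^*$ becomes part of $Y_i$, which does not happen in a good round.
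So all these gains are disjoint. Summing over the good rounds gives $|N_I|+\mu(\Gamma)\ge B\cdot B^{\ell-1}$, a contradiction.
\end{proof}

We now combine the two bounds. The statement covers prefixes of the run, because Section~\ref{sec:return} abandons runs before they end.

\begin{theorem}\label{thm:assisted}
For any choice of the return paths, the algorithm of Section~\ref{sec:algorithm} terminates and explores $G$.
At any moment at which it has at most $k\ge1$ trails, it has made $O(k\log^{15}m)\cdot\OPT$ moves.
\end{theorem}
\begin{proof}
Fix a moment, and let $x$ be a vertex that was unfinished when the latest call at level $h$ started.
For each value of $M$, set aside the last call at level $h$ with this value.
The map has at most $2m$ edges, so $M\le4m$, and the numbers $B^h\le M$ of these calls sum to at most $8m$.

Any other call $I$ at level $h$ is not interrupted, and $x$ is unfinished throughout it.
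Let $F$ consist of all edges of $K$ and $Z$ of all its vertices.
This is a witness by Lemma~\ref{lem:trails}(a) and the choice of $h$, and its gain is $N_I$.
By Lemma~\ref{lem:progress}, $B^h\le\sum_{e\in N_I}(2+c(e))$.
The sets $N_I$ are disjoint, and every edge of $G$ occurs at most twice in $K$.
By Lemma~\ref{lem:dual}, the numbers $B^h$ of these calls sum to at most $4m+2\OPT$.

Hence the sum of $B^h$ over all calls at level $h$ is at most $14\OPT$.
In particular, the number of these calls is bounded, and each of them is finite.
Probes account for at most $2m$ moves. Lemma~\ref{lem:cost} with $L=O(\log m)$ bounds the others.
\end{proof}

\section{Unknown return paths}\label{sec:return}

A real agent cannot request return paths. When it needs one that it does not know, it starts a fresh run of the algorithm to look for it.

Let $H$ be the graph of all edges the agent has really traversed.
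Since $H$ is the trace of a single walk, its strong components are linearly ordered, and the agent is in the last one.
A move can merge only a final segment of this order.
The \emph{mass} of a vertex is the amount, if positive, by which its in-degree in $H$ exceeds its out-degree in $G$.
The mass of a component is the sum over its vertices. Masses never decrease, and they total at most $d$.

We keep a stack of runs whose start vertices lie in distinct components of $H$, in the order of the components.
Initially there is one run, started at $s$.
Only the top run moves the agent. Each run has its own map and regards an edge as explored only if it has probed the edge itself.
\begin{itemize}
\item Suppose that the top run requests a return path from $u$. If $H$ contains a path from $u$ to the start of the run, we supply it. Otherwise the run waits, and a new run with start $u$ is pushed.
\item Suppose that a move brings the starts of several runs into one component. We keep a run whose component had the largest mass before the move and discard the others. If the kept run is waiting at $u$, the agent walks to $u$, we supply a return path, and the run continues.
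\end{itemize}
In the second case, the merged component contains every vertex visited since the kept run started. So both required paths exist in $H$.
When a run terminates, the agent has traversed all edges and walks back to $s$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A run is pushed at $u$ only if $u$ has positive surplus, by Lemma~\ref{lem:trails}(b), and only if the component of $u$ contains no start of a run on the stack.
Afterwards that component always contains one.
So there are at most $d$ pushes.
By Theorem~\ref{thm:assisted}, some run eventually terminates.
The walks to waiting runs and the final walk to $s$ take at most $(d+1)m$ moves.

Consider the trails of one run. At most one was formed by a closed first probe, and at most one is waiting for its return path.
Each of the others was formed by an open probe that got stuck in the component of the start of the run.
By Lemma~\ref{lem:trails}(b), the number of trails is at most the mass of this component plus $2$.
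When a run is discarded, its component becomes part of one with at least twice the mass.
Each unit of mass is therefore counted for at most $\log d$ discarded runs.
The final numbers of trails of all runs thus sum to at most $d\log d+d+2(d+1)$.

The value $\OPT$ does not depend on the start vertex.
By Theorem~\ref{thm:assisted}, all runs together make $O(d\log(2d)\log^{15}m)\cdot\OPT$ moves. Since $d\le m\le\OPT$, the theorem follows.
\end{proof}

\section{Open problems}\label{sec:open}

Is the optimal competitive ratio $\Theta(d)$?
Theorem~\ref{thm:main} shows that a lower bound of $d^{1+\varepsilon}$ would need graphs with $2^{d^{\Omega(\varepsilon)}}$ edges.
The dependence on $m$ enters through the number of levels and the halving steps of the tasks.
In undirected exploration, a similar dependence on the size of the graph was first reduced~\cite{Kli26,Bal26} and then removed~\cite{BCZ26}.
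Even a bound of $d\log^{O(1)}d$ for graphs of arbitrary size remains open.

\begin{thebibliography}{99}
\small
\bibitem{AH00} S.~Albers, M.~R.~Henzinger. Exploring unknown environments. \emph{SIAM J. Comput.} 29(4):1164--1188, 2000.
\bibitem{Bal26} J.~Balig\'acs. Sublogarithmic online graph exploration. arXiv:2611.14827, 2026.
\bibitem{BCZ26} J.~Balig\'acs, C.~Coester, M.~Zbysi\'nski. Constant-competitive online graph exploration. arXiv:2612.00170, 2026.
\bibitem{Cos24} R.~Cosson. Breaking the $k/\log k$ barrier in collective tree exploration via tree-mining. \emph{Proc. SODA}, 2024.
\bibitem{CMV23} R.~Cosson, L.~Massouli\'e, L.~Viennot. Efficient collaborative tree exploration with breadth-first depth-next. \emph{Proc. DISC}, 2023.
\bibitem{DP99} X.~Deng, C.~H.~Papadimitriou. Exploring an unknown graph. \emph{J. Graph Theory} 32(3):265--297, 1999. Preliminary version in \emph{Proc. FOCS}, 1990.
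\bibitem{EJ73} J.~Edmonds, E.~L.~Johnson. Matching, Euler tours and the Chinese postman. \emph{Math. Program.} 5:88--124, 1973.
\bibitem{FT05} R.~Fleischer, G.~Trippen. Exploring an unknown graph efficiently. \emph{Proc. ESA}, LNCS 3669, 11--22, 2005.
\bibitem{FW16} K.-T.~Foerster, R.~Wattenhofer. Lower and upper competitive bounds for online directed graph exploration. \emph{Theor. Comput. Sci.} 655:15--29, 2016.
\bibitem{KP94} B.~Kalyanasundaram, K.~R.~Pruhs. Constructing competitive tours from local information. \emph{Theor. Comput. Sci.} 130(1):125--138, 1994.
\bibitem{Kli26} M.~Klimm. A sublogarithmic competitive algorithm for online graph exploration. arXiv:2611.14755, 2026.
\bibitem{Kwe97} S.~Kwek. On a simple depth-first search strategy for exploring unknown graphs. \emph{Proc. WADS}, LNCS 1272, 1997.
\bibitem{MMS12} N.~Megow, K.~Mehlhorn, P.~Schweitzer. Online graph exploration: New results on old and new algorithms. \emph{Theor. Comput. Sci.} 463:62--72, 2012.
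\bibitem{MPVX15} G.~L.~Miller, R.~Peng, A.~Vladu, S.~C.~Xu. Improved parallel algorithms for spanners and hopsets. \emph{Proc. SPAA}, 2015.
\bibitem{MPX13} G.~L.~Miller, R.~Peng, S.~C.~Xu. Parallel graph decompositions using random shifts. \emph{Proc. SPAA}, 2013.
\end{thebibliography}

\appendix
\section{Proof of the partition lemma}\label{app:partition}

The argument follows~\cite{MPX13,MPVX15}. Randomness serves only to prove existence, and the algorithm can find the partition by exhaustive search.

\begin{proof}[Proof of Lemma~\ref{lem:partition}]
Give each point $z$ an independent exponential shift $X_z$ of rate $\lambda=1/(32tL)$.
Assign each point $a$ to the centre $z$ that maximizes $X_z-D(a,z)$.
This maximum is at least $X_a\ge0$, so $D(a,z)\le X_z$.
The probability that some shift exceeds $(L+2)/\lambda$ is at most $2^Le^{-L-2}\le e^{-2}$. Otherwise the bound on the diameters holds.

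If the set with centre $z$ comes within distance $2t$ of $a$, then $X_z-D(a,z)$ is within $4t$ of the maximum for $a$, by the triangle inequality.
Condition on the $(i+1)$st largest of the finite values $X_z-D(a,z)$ and on which $i$ centres have larger values.
By memorylessness, each of these $i$ centres independently exceeds that value by more than $4t$ with probability at least $e^{-4t\lambda}$.
Hence
\[
\Pr[\nu(a)\ge i+1]\le(1-e^{-4t\lambda})^i\le(8L)^{-i}.
\]
So some point has $\nu(a)>L+1$ with probability at most $2^L8^{-L-1}\le1/8$.
Moreover, $\mathbb E[\nu(a)-1]\le1/(7L)$, and by Markov's inequality the weighted bound fails with probability at most $1/7$.
The three failure probabilities sum to less than $1$.
\end{proof}

\section{Tightness of the dependence on the deficiency}\label{app:tight}

The linear lower bound is due to Koutsoupias~\cite{DP99}. We include a proof to record that small instances suffice.

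\begin{theorem}\label{thm:lower}
For every sufficiently large $d$ and every deterministic algorithm, there is an instance with deficiency at most $d$ and $O(d^2)$ edges on which the number $\ALG$ of moves is $\Omega(d)\cdot\OPT$.
\end{theorem}
\begin{proof}
The adversary begins with a path $Q$ of $d^2$ edges from a vertex $a$ to $s$, and with one \emph{spare} edge leaving $s$.
A \emph{gadget} consists of new vertices $y,y'$, edges $(y,y')$ and $(y',z)$ for an old vertex $z$, and one spare edge at each of $y$ and $y'$.
The first edge that the agent takes out of $y$ or $y'$ is declared not to be the spare one, so an agent entering a new gadget is led to $z$.
The spare edges form a binary tree, in which an edge that leads to a gadget has the two spare edges of this gadget as its children.

One spare edge is the \emph{root}, initially the one at $s$. The root and its descendants are \emph{live}.
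The vertex $a$ is \emph{dead}, and so are the vertices of a gadget whose entering spare edge is neither live nor an ancestor of the root.
Initially $a$ holds $d$ credits.
When the agent first takes a live edge, it leads to a new gadget whose vertex $z$ is dead and holds a credit. This credit moves to the tail of the live edge.
Any other spare edge becomes a loop.
Whenever $N=\lfloor d/2\rfloor$ live edges have been taken, the root moves to a child whose subtree contains fewer than $N/2$ taken edges.

An untaken live edge always exists, and dead vertices stay dead.
After $i$ moves of the root, at most $2i+N$ credits are on vertices that are not dead.
So the adversary can continue for $\lfloor d/4\rfloor$ moves of the root, creating $\Theta(d^2)$ gadgets. It then turns all remaining spare edges into loops.
The only way out of the dead vertices is $Q$, which the agent must therefore traverse after each new gadget. Hence $\ALG=\Omega(d^4)$.

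Every vertex is reachable from $s$ and reaches $a$, so the graph is strongly connected.
A vertex other than $a$ receives an additional incoming edge only for a credit, and so only after its spare edge has led to a gadget.
Thus only $a$ has a surplus, and it is less than $d$.
Finally, $m=O(d^2)$ and $\OPT\le(d+1)m=O(d^3)$.
\end{proof}

\end{document}
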